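\documentclass[leqno,11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\rd}{\mathrm d}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bI}{\mathbf I}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\SU}{\mathrm{SU}}
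\newcommand{\tk}{\tilde\kappa}

\title{$G_2$--instantons from degenerate Fueter sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Walpuski constructed $G_2$--instantons that bubble along an associative submanifold, assuming that the background instanton, the submanifold and a Fueter section are all non-degenerate. We reduce this gluing problem to a finite-dimensional variational problem without any of these assumptions. We deduce that non-degeneracy can be replaced by the non-vanishing of local Morse homology, and transversality of the wall-crossing by a change of sign. The background may be reducible and the $G_2$--structures need only be coclosed. We apply the reduction to exhibit such a wall-crossing in a family of metrics with holonomy $G_2$ on a compact manifold.
\end{abstract}

\section{Introduction}

Let $Y$ be a compact oriented $7$--manifold with a $G_2$--structure $\phi$ which is \emph{coclosed}, that is, $\psi=*\phi$ is closed. Let $G$ be a compact Lie group. A connection $A$ on a $G$--bundle over $Y$ is a \emph{$G_2$--instanton} if
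\[ F_A\wedge\psi=0. \]
Donaldson and Thomas \cite{DT} proposed to count these connections. The count may change along a family $(\psi_t)$, because instantons can concentrate along associative submanifolds \cite{Tian}. According to Donaldson and Segal \cite{DS}, the simplest such degeneration is described by a $G_2$--instanton $B$, a compact associative submanifold $P$, and a Fueter section $\fI$ of a bundle $\mathring\fM\to P$ of moduli spaces of centred framed ASD instantons.

We say that $G_2$--instantons $A_i$ for $\psi_{t_i}$ \emph{bubble to} $(B,P,\fI)$ at scales $\lambda_i\to0$ if $t_i\to0$ and, up to gauge, the following holds: $A_i\to B$ in $C^\infty_{\rm loc}(Y\setminus P)$, and there are submanifolds $P_i\to P$ such that the restrictions of $A_i$ to the normal fibres of $P_i$, magnified by $1/\lambda_i$, converge to the instantons given by $\fI$.

Which triples are such limits? Let $\hat v$ be the vector field on $\mathring\fM$ generating dilations, and call $\fI$ \emph{normalised} if $\|\hat v\circ\fI\|_{L^2}=1$. The Fueter equation $\fF\fI=0$ is the case $\nu=0$ of the eigenvalue problem
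\begin{equation}\label{eq:eigen}
 \fF\fI=\nu\cdot\hat v\circ\fI,\qquad \nu\in\R.
\end{equation}
Walpuski \cite[Theorem 1.2]{W} proved that $(B,P,\fI)$ is a limit under the following assumptions: the family is torsion-free, $B$ is irreducible and unobstructed, $P$ is unobstructed, the linearised Fueter operator has one-dimensional kernel, and the resulting eigenvalue $\nu(t)$ has $\nu'(0)\neq0$. The construction has been adapted to $\mathrm{Spin}(7)$--manifolds \cite{W7} and to resolutions of $G_2$--orbifolds \cite{Platt}, again under non-degeneracy assumptions. It underlies the discussions of wall-crossing in \cite{JoyceConj,DW}.

We replace these assumptions by topological ones. The equations for $B$ and $P$ are variational, and so is \eqref{eq:eigen} for normalised sections. An isolated solution therefore has a local Morse homology, which we take with coefficients in a fixed field (Definition~\ref{def:essential}). We call a solution, or a compact manifold of solutions, \emph{essential} if it is isolated and this homology is not zero. Non-degenerate solutions are essential. So are isolated solutions of non-zero degree, however degenerate, and Morse--Bott families (over $\Z/2$), whatever their Euler characteristic.

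\begin{theorem}\label{thm:A}
Let $(\psi_t)_{t\in(-T,T)}$ be a smooth family of coclosed $G_2$--structures on $Y$. Suppose that, for $\psi_0$:
\begin{itemize}
\item $B$ is an essential $G_2$--instanton, possibly reducible and obstructed;
\item $P$ is an essential associative submanifold, possibly obstructed;
\item $K$ is an essential compact connected manifold of normalised Fueter sections for $(B,P)$, along which the kernel of the linearised Fueter operator has constant dimension.
\end{itemize}
Assume that $t\nu>0$ for all solutions $(t,B',P',\fI',\nu)$ near these data with $t\neq0$, or that $t\nu<0$ for all of them. Then a sequence of $G_2$--instantons bubbles to $(B,P,\fI)$ for some $\fI\in K$.
\end{theorem}

In the basic case $K$ is a single section, or its orbit under the identity component of the stabiliser of $B$. The condition on the kernel is then automatic, and the conclusion holds for every $\fI\in K$.

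Theorem~\ref{thm:A} is deduced from Theorem~\ref{thm:red}, which assumes neither non-degeneracy nor isolatedness. It provides a function on a finite-dimensional manifold whose critical points are $G_2$--instantons and whose gradient is close to the Kuranishi map of $(B,P,\fI)$. It has two further consequences. The first gives solutions at every scale, and allows $B$ or $P$ to be created or destroyed at $t=0$.

\begin{theorem}\label{thm:B}
Let $(\psi_t)$ be as above and let $B$ be irreducible. Suppose that $(0,B,P,\fI)$ is isolated, up to gauge, among the quadruples $(t,B',P',\fI')$ with $\fI'$ a normalised Fueter section, and that it has non-zero degree as a zero of the Kuranishi map. Then for every small $\lambda>0$ there is a $G_2$--instanton $A_\lambda$ for some $\psi_{t(\lambda)}$, and $A_\lambda$ bubbles to $(B,P,\fI)$ at scale $\lambda$. If the zero is regular, then $t(\lambda)$ can be chosen continuous.
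\end{theorem}

Walpuski's hypotheses imply that the zero is regular, so Theorem~\ref{thm:B} contains his theorem.

The second consequence concerns bubbles of charge one for $G=\mathrm{Sp}(k)$, for example $G=\SU(2)$. Here a Fueter section is a nowhere vanishing element of the kernel of a twisted Dirac operator on $P$, up to sign, for some spin structure. Eigenvalues may now cross zero in both directions.

\begin{theorem}\label{thm:C}
Let $(\psi_t)$ be as above and $G=\mathrm{Sp}(k)$. Let $B$ be unobstructed, possibly reducible, and let $P$ be connected and unobstructed. Let $D_t$ be the twisted Dirac operators of their continuations $(B_t,P_t)$. Suppose that $D_t$ is invertible for $t\ne0$, that its spectral flow is not zero, and that every non-zero element of $\ker D_0$ is nowhere vanishing. Then a sequence of $G_2$--instantons bubbles to $(B,P,\fI)$ for some $\fI$ represented by an element of $\ker D_0$.
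\end{theorem}

Walpuski remarked that no example satisfying his hypotheses was known. Explicit bubbling families exist on a non-compact manifold \cite{LO}. Since we may take $B$ to be trivial and need not assume that $P$ is unobstructed, we can realise the wall-crossing on a compact manifold with full holonomy.

\begin{theorem}\label{thm:D}
There are a compact $7$--manifold $Y$, a family $(\phi_t)_{t\in(-T,T)}$ of torsion-free $G_2$--structures with holonomy $G_2$, and a spin $3$--torus $P\subset Y$, associative for all $t$, with the following properties.
\begin{itemize}
\item The Dirac operator of $P$ is invertible for $t\neq0$ and has real spectral flow $\pm4$.
\item For every small $\lambda>0$ there is an irreducible $\SU(2)$--instanton $A_\lambda$ for some $\phi_{t(\lambda)}$. As $\lambda\to0$, it bubbles at scale $\lambda$ to the trivial connection, $P$, and a Fueter section of charge one.
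\end{itemize}
\end{theorem}

\begin{remark}
The hypotheses of Theorem~\ref{thm:A} cannot all be dropped. Let $Y=T^3\times T^4$ and $P=T^3$, let $B$ be the trivial $\SU(2)$--connection, and let $\fI$ be a constant spinor. We claim that no torsion-free structure $\phi$ admits an instanton with $c_2$ dual to $P$. Such a $\phi$ is flat, so we may assume that it is constant. For a constant vector $v$ tangent to $T^3$,
\[ |i_vF|^2\vol=-\tfrac12\, v^\flat\wedge i_v\langle F\wedge F\rangle\wedge\phi \]
integrates to zero. Thus $i_vF=0$, and we obtain an ASD connection of charge one on a flat $4$--torus. There is none \cite{BvB}. Essentiality is also needed in the finite-dimensional part of the proof: $x^3+(t+x)\lambda^2$ has no critical point $(x,\lambda)$ with $\lambda>0$.

We do not prove that every instanton close to $(B,P,\fI)$ arises from our construction. Nor do we treat sections which meet the ideal boundary of $\mathring\fM$, such as spinors with zeros.
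\end{remark}

\begin{remark}
The pregluing, the splitting of the linearised operator, the blow-up argument and the use of bidegrees in the quadratic estimate come from \cite{W}. We prove the estimates afresh, in different norms. Gluing with obstruction bundles goes back to Taubes \cite{Taubes} and Donaldson \cite{Don}. That spectral flow forces bifurcation in variational problems is due to Fitzpatrick, Pejsachowicz and Recht \cite{FPR}. In the proof of Theorem~\ref{thm:A} we attach $\lambda=0$ as a boundary and distinguish boundary-stable from boundary-unstable rest points. This device is borrowed from Kronheimer and Mrowka's treatment of reducible monopoles \cite{KM}.
\end{remark}

\section{Review of geometry of coclosed $G_2$--structures}

For a connection $A$, the operator
\[ L_A(\xi,a)=\big(\rd_A^*a,\ \rd_A\xi+*(\psi\wedge\rd_Aa)\big) \]
on adjoint-valued $0$-- and $1$--forms is elliptic. It is self-adjoint because $\rd\psi=0$. If $B$ is a $G_2$--instanton, then $\ker L_B=H^0\oplus H^1$ splits by degree. One calls $B$ \emph{irreducible} if $H^0=0$ and \emph{unobstructed} if $H^1=0$.

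A $3$--dimensional submanifold $P$ is associative, for a suitable orientation, if and only if $(i_v\psi)|_P=0$ for all vectors $v$. We identify a tube around $P$ with a tube in its normal bundle $N$ by the exponential map. We write $y$ for the fibre variable and $r=|y|$. Along $P$,
\[ \psi=\vol_N+\sigma,\qquad \sigma=-e^{23}\wedge\omega_1-e^{31}\wedge\omega_2-e^{12}\wedge\omega_3. \]
Here $(e_i)$ is a positive orthonormal frame of $P$, and $\omega\colon e_i\mapsto\omega_i=\langle I_i\,\cdot,\cdot\rangle$ identifies $TP$ with $\Lambda^+N^*$.

A metric connection $\nabla$ on $N$ extends $\vol_N$ and $\sigma=\sigma_\nabla$ to the total space. It also defines a metric with Hodge star $*_0$, and a bigrading of forms by (horizontal, vertical) degree. Clifford multiplication on vertical $1$--forms is $\gamma(e_i)a=*_0(e^i\wedge a\wedge\sigma)$. The torsion of $\psi$ can be absorbed into $\nabla$; compare \cite{AS}.

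\begin{prop}\label{prop:wedge}
There is a canonical metric connection $\nabla$ on $N$ with $\sum_i(\nabla_{e_i}\omega)(e_i)=0$ such that, for every $2$--form $\Theta$ with $\Theta^{0,2}$ anti-self-dual,
\[ *(\Theta\wedge\psi)=*_0(\Theta^{1,1}\wedge\sigma)+O(r^2)\Theta^{0,2}+O(r)\Theta^{1,1}+O(1)\Theta^{2,0}. \]
The coefficients are smooth tensors. Up to sign, the linearised associative equation is the Dirac operator $\sum I_i\nabla_{e_i}$.
\end{prop}

\begin{proof}
Start with any metric connection for which $\omega$ is parallel. Then $\rd\sigma_\nabla$ has horizontal degree four, so it vanishes. Let $s_\lambda(y)=\lambda y$. As $\lambda\to0$, the closed forms $\lambda^{-2}s_\lambda^*\psi$ converge to $\sigma_\nabla+\vol_P\wedge\langle Sy,\rd y\rangle$ for an endomorphism $S$ of $N$. This limit is closed, so $S$ is symmetric.

Adding $\sum e^i\otimes\Gamma_i$ to $\nabla$ changes $\sigma_\nabla$ by $-\vol_P\wedge\langle\sum I_i\Gamma_iy,\rd y\rangle$. Since $\mathrm{Sym}^2N=\R\oplus\Lambda^+\otimes\Lambda^-$, there is a unique choice $\Gamma_i=\tau I_i+\Gamma_i^-$, with $\tau$ a function and $\Gamma_i^-\in\Lambda^-$, which removes $S$. The resulting connection is independent of the initial one. The identity for $\nabla\omega$ follows from $[I_i,I_i]=0$. Restricting $i_v\sigma$ to graphs gives the last assertion.

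Now write $\psi=\vol_N+\sigma+\psi_1+O(r^2)$ with $\psi_1$ linear in $y$. We have arranged that $\psi_1^{3,1}=0$. Since $G_2$--forms constitute an open orbit, $\psi=m^*(\vol_N+\sigma)$ for a field of automorphisms $m=1+m_1+O(r^2)$. The metric induced on the fibres is Euclidean up to $O(r^2)$, so the vertical block of $m_1$ is skew. Its off-diagonal blocks do not contribute to $\psi_1^{2,2}$. Hence $\psi_1^{2,2}$ takes values in $\Lambda^2T^*P\otimes\Lambda^+N^*$. It follows that $\Theta^{0,2}\wedge\psi_1=0$, which gives the formula.
\end{proof}

We always use this connection. If $\phi$ is torsion-free, it is the one induced by the Levi-Civita connection.

\section{Fueter sections of instanton moduli bundles}

Let $M$ be a moduli space of non-flat framed ASD instantons on $\R^4$ of fixed topological type. We use the following standard facts; see \cite[Section 3]{W} and \cite{Mac}. The tangent space $T_IM$ is the decaying kernel of $\delta_I=(\rd_I^*,\rd_I^+)$, and $\delta_I^*$ has no decaying kernel. The $L^2$ metric is hyperk\"ahler, with complex structures $\gamma(e_i)$, and its Levi-Civita connection is given by $L^2$ projection. There is a hyperk\"ahler splitting $M=\mathring M\times\R^4$, where $\mathring M$ consists of the centred instantons and $u\in\R^4$ corresponds to $-i_uF_I$. The generator $\hat v=-i_yF_I$ of dilations is a homothety and is the gradient of $\frac14\int r^2|F_I|^2$. Hence $\nabla\hat v=\mathrm{id}$.

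Let $N$ be an oriented Euclidean bundle of rank four over any manifold, with a metric connection. Let $E_\infty$ be a $G$--bundle over the same manifold, with a connection $B_\infty$. Denote by $\fM$ and $\mathring\fM$ the associated bundles with fibres $M$ and $\mathring M$.

\begin{prop}[Donaldson--Segal \cite{DS}, Haydys \cite{Hay}; see {\cite[Section 4]{W}}]\label{prop:I}
A section $\fI$ of $\fM$ determines a $G$--bundle with connection $I$ over $N$, naturally with respect to pullback and dilation. The restriction $I|_{N_x}$ represents $\fI(x)$, and $i_vF_I^{1,1}=\nabla_v\fI$ for horizontal $v$. In radial gauge from infinity, $I=B_\infty+i$ with $i^{0,1}=O(r^{-3})$ and $i^{1,0}=O(r^{-2})$.
\end{prop}

We need these bounds to persist under horizontal derivatives and to gain a factor $r^{-1}$ under vertical ones. For $i^{0,1}$ this follows from smoothness over $S^4$. Its leading term is $r^{-4}c_{jk}y^j\rd y^k$ with $c$ skew, and this term is coclosed. In parallel trivialisations along a curve tangent to $v$, the component $i(v)$ is the decaying solution of
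\[ \Delta_I\,i(v)=\rd_I^*\partial_vI=O(r^{-5}). \]
Kato's inequality and the maximum principle give $i(v)=O(r^{-2})$. Scaled elliptic estimates and differentiation of this equation bound the derivatives. Any section of the vertical tangent bundle $\fI^*V\fM$ is a component of $F^{1,1}$ for a larger family, so it is $O(r^{-3})$ in the same sense.

Now let $P$ be associative, and let $(E_\infty,B_\infty)$ be the restriction to $P$ of a bundle $E_0\to Y$ with a connection $B$. For a section $\fI$ of $\mathring\fM$ put $\fF\fI=\sum\gamma(e_i)\nabla_{e_i}\fI$. On $\fI^*V\fM=\fI^*V\mathring\fM\oplus N$ we have the operator
\[ D=\sum\gamma(e_i)\nabla_{e_i}=D_\fI\oplus D_P. \]
It is self-adjoint by Proposition~\ref{prop:wedge}. The summands are the linearisations of $\fF$ and, up to sign, of the associative equation. We call $P$ \emph{unobstructed} if $H_P=\ker D_P$ vanishes.

We abbreviate $\hat v\circ\fI$ to $\hat v$. Since $\nabla\hat v=\mathrm{id}$, we have $D_\fI\hat v=\fF\fI$. It follows that $\fF$ is the $L^2$ gradient of $\mathcal S(\fI)=\frac12\langle\fF\fI,\hat v\rangle_{L^2}$.

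For $G=\mathrm{Sp}(k)$ and charge one, the ADHM construction gives $\mathring M=(\mathbf H^k\setminus0)/{\pm1}$ with its flat metric. In this case $\fF$ and $D_\fI$ lift to a twisted Dirac operator. If $\phi$ is torsion-free, it is the spin Dirac operator of $P$ twisted by $B|_P$.

\section{The Kuranishi family}\label{sec:kur}

Let $(\psi_t)$ be a smooth family of coclosed $G_2$--structures. Let $B$ be \emph{any} $G_2$--instanton and $P$ \emph{any} compact associative submanifold for $\psi_0$. Let $K$ be a compact set of normalised Fueter sections along which $\dim\ker D_\fI$ is constant; for example, $K$ may be any single section. We thicken these data in three steps, each an application of the implicit function theorem. All kernels carry their $L^2$ norms.

\emph{The submanifold.} For $u\in H_P$ let $\beta(u)$ be the $3$--form $\pm\langle u,y\rangle\vol_P$, cut off outside a thin tube around $P$. Choose the sign so that $*(F\wedge\rd\beta(u))=i_uF$ along $P$ for anti-self-dual $F$. The bound $|\rd\beta(u)|\leq c|u|$ is independent of the width of the tube. We fix the width so that
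\begin{equation}\label{eq:thin}
 \|F_B\wedge\rd\beta(u)\|_{L^2}\leq|u|/10.
\end{equation}
For small $(t,n)\in\R\times H_P$ there is a unique small pair, consisting of $\kappa_P(t,n)\in H_P$ and a normal field in $n+H_P^\perp$, such that the graph of the field is associative for $\psi_t+\rd\beta(\kappa_P)$.

\emph{The background.} For small $p=(t,n,\theta)\in\R\times H_P\times H^1$, let $P_p$ be this graph and put $\psi_p=\psi_t+\rd\beta(\kappa_P)$. From now on the metric is that of $\psi_p$, unless an operator or kernel of $B$ is meant. There are unique small solutions $B_p\in B+\theta+(H^1)^\perp$, $\xi_p\in(H^0)^\perp$ and $\kappa_B(p)\in H^1$ of
\[ \rd_B^*(B_p-B)=0,\qquad *(F_{B_p}\wedge\psi_p)+\rd_B\xi_p=\kappa_B. \]
The Bianchi identity gives $\rd_{B_p}^*\rd_B\xi_p=\rd_{B_p}^*\kappa_B$. Projecting to $(H^0)^\perp$ expresses $\xi_p$ as the image of $\kappa_B$ under a linear map which vanishes at $p=0$. Therefore
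\begin{equation}\label{eq:j}
 *(F_{B_p}\wedge\psi_p)=j\kappa_B,
\end{equation}
where $j=j_p$ is a smooth family of linear maps from $H^1$ to $1$--forms, and $j_0$ is the inclusion. We extend $j$ by the identity on $H^0$.

\emph{The section.} For $(p,\fI)$ near $\{0\}\times K$, the eigensections of $D_\fI$ with small eigenvalue span a smooth vector bundle $H_\fI$. Along $K$ it equals $\ker D_\fI$. Let $U'$ be a small neighbourhood of $K$ in
\[ \{(p,\fI): \fI\text{ is a normalised section for }(\psi_p,B_p,P_p),\ \fF\fI\in H_\fI\}. \]
This is a finite-dimensional manifold of smooth sections, and $p$ is a submersion on it. Since $D_\fI\hat v=\fF\fI$, we have $\hat v\in H_\fI$ on $U'$.

Put $U=U'\times(0,\lambda_0)$. A point $z=(p,\fI,\lambda)$ stands for the section $\fI_\lambda=s_{1/\lambda}^*\fI$. The \emph{Kuranishi map} is
\[ \kappa(z)=(\kappa_B,\kappa_P,\lambda\fF\fI)\in H:=H^1\oplus H_P\oplus H_\fI. \]
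In Theorem~\ref{thm:B} we mean its version $(\kappa_B,\kappa_P,\fF\fI)$ on $U'$. Note that $\dim U'=\operatorname{rk}H$.

Let $\bP\subset U\times Y$ be the union of the $P_p$, and let $\bB$ be the connection over $U\times Y$ defined by the $B_p$. Extend the connections on the normal bundles of the $P_p$ to a metric connection over $\bP$. Lift each tangent vector $\dot z$ of $U$ to a vector field $(\dot z,X)$ which, on a fixed tube, is the horizontal lift of a field tangent to $\bP$. We make these choices over the space of parameters $(t,n)$, so $X$ is linear in $(\dot t,\dot n)$. We also use them to regard elements of $H_P$ as normal fields of $P_p$.

Let $U_t$ and $U'_t$ be the fibres over $t$, and let $\pr$ be the projection to $H_\fI$. We identify $TU_t$ with $H$ by
\begin{equation}\label{eq:TU}
 \dot z\mapsto\big(\dot\theta,\ \dot n,\ \lambda\pr\nabla_{\dot z}\fI+\dot\lambda\hat v\big).
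\end{equation}
This is an isomorphism near $K$. It gives $U_t$ a conical metric $|\dot z|$, which we use for gradients. We also use the cylindrical metric $g_{U'}+\lambda^{-2}\rd\lambda^2$. On $TU_t$ we have $|\dot z|_{\rm cyl}\lesssim\lambda^{-1}|\dot z|$.

Here and below, $\lesssim$ denotes an inequality up to a constant independent of $z$. The symbol $o(1)$ denotes a quantity that can be made arbitrarily small by shrinking $U'$ and $\lambda_0$.

\begin{theorem}\label{thm:red}
After shrinking $U'$ and $\lambda_0$, there are connections $\tilde A_z$ for $z\in U$, a smooth section $\tk$ of $H$ over $U$, and smooth functions $f_t\colon U_t\to\R$, with gradients depending smoothly on $t$, such that:
\begin{enumerate}
\item[(i)] If $\tk(z)=0$, then $\tilde A_z$ is a $G_2$--instanton for $\psi_t$. If a sequence of zeros tends to $(0,\fI,0)$ with $\fI\in K$, then the instantons bubble to $(B,P,\fI)$ at the scales $\lambda$.
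\item[(ii)] The difference $\tk-\kappa$ and its first derivatives in the cylindrical metric are $\lesssim\lambda^{4/3}$.
\item[(iii)] $|\grad f_t-\tk|\leq\frac14|\tk|$.
\end{enumerate}
If a compact group acts on $E_0\to Y$ preserving the orientation, all $\psi_t$, $B$, $P$ and $K$, then $\tk$ and $\grad f_t$ can be chosen equivariant.
\end{theorem}

The proof occupies Sections~\ref{sec:pre}--\ref{sec:CS}. All choices in it can be made equivariantly.

We end this section by describing the flow of $-\kappa$. By \eqref{eq:TU}, this vector field consists of a vector field $Z$ on $U'_t$ and an equation $\dot\lambda=-\hat\nu\lambda$, where $\hat\nu$ is a function on $U'$. Along $Z$,
\[ \dot n=-\kappa_P(t,n),\qquad\dot\theta=-\kappa_B(t,n,\theta),\qquad\pr\nabla_Z\fI=-\fF\fI+\hat\nu\hat v. \]
A zero of $Z$ is thus an associative submanifold, an instanton and a solution of \eqref{eq:eigen}, all for $\psi_t$, with $\nu=\hat\nu$.

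The system is triangular, and each equation has a strict Lyapunov function when the preceding variables are at rest. For the first two, take the integral of $\psi_t$ over a short chain from $P$ to $P_p$, and the Chern--Simons functional of $B_p$ with respect to $\psi_p$. Up to a non-zero constant and a relative error $o(1)$, their gradients in $n$ and $\theta$ are $\kappa_P$ and $\kappa_B$. For the third, $Z\mathcal S=-\|\fF\fI-\hat\nu\hat v\|^2$ when $p$ is at rest. In particular, \emph{every recurrent point of $Z$ is a zero}.

\begin{definition}\label{def:essential}
Put $t=0$. Consider the rest point $0$ of the first equation, the rest point $0$ of the second equation with $n=0$, and the set $K$ of rest points of the third equation with $p=0$. We call $P$, $B$ or $K$, respectively, \emph{essential} if there are no other rest points nearby and the Conley index has non-zero reduced homology. This homology is the local Morse homology of the reduced functional.
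\end{definition}

\section{Pregluing construction}\label{sec:pre}

Let $r$ be the distance from $P_p$, and fix a tube $\{r\leq2r_0\}$. Let $w$ be a smooth weight, equal to $(\lambda^2+r^2)^{1/2}$ on the tube and comparable to $1$ outside it. Let $\chi^-$ be a fixed function of $r/\lambda$ which is $0$ for $r\leq\lambda$ and $1$ for $r\geq2\lambda$. Let $\chi^+$ be a function of $r$ which is $1$ for $r\leq r_0$ and is supported in the interior of the tube.

We say that a tensor is $O(\lambda^aw^b)$ if this bound holds, uniformly in $z$, for the tensor and each of its iterated covariant derivatives along horizontal lifts, along $\lambda\partial_\lambda$, and along $w\partial_{y^k}$. The horizontal directions include those of $U'$. Such estimates can therefore be differentiated with respect to $z$.

Let $\bI$ be the connection which Proposition~\ref{prop:I} associates with the section $\fI_\lambda$ over $\bP$. Put $\bB_\infty=\bB|_\bP$. In radial gauges, $\bB=\bB_\infty+\mathbf b$ and $\bI=\bB_\infty+\mathbf i$. For $r\geq\lambda$,
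\[ \mathbf b=O(w),\qquad\mathbf i^{0,1}=O(\lambda^2w^{-3}),\qquad\mathbf i^{1,0}=O(\lambda^2w^{-2}). \]
These gauges identify the two bundles off $\bP$. On the glued bundle put
\[ \bA=\bB_\infty+\chi^-\mathbf b+\chi^+\mathbf i, \]
extended by $\bB$ outside the tube. Let $A=A_z$ be its restriction to $\{z\}\times Y$. On the tube, $\bA-\bI=O(w)$.

For a section $s$ of $\fI^*V\fM$ define
\[ \iota s=\lambda^{-1}\chi^+s_{1/\lambda}^*s=O(\lambda w^{-3})s. \]
Let $\pi$ be the fibrewise adjoint of $\iota$. That is, $\langle\pi f,s\rangle_x=\int_{N_x}\langle f,\iota s\rangle\,\rd y$, where only the vertical $1$--form component of $f$ and the flat metric enter. Then $\pi\iota=1+O(\lambda^2)$.

\begin{prop}\label{prop:pre}
We have $F_\bI^{0,2}=O(\lambda^2w^{-4})$, $F_\bI^{1,1}=O(\lambda^2w^{-3})$ and
\begin{gather}
 F_\bA=\chi^-F_\bB+\chi^+\big(F_\bI^{0,2}+F_\bI^{1,1}\big)+O(\lambda^2w^{-2}),\label{eq:F}\\
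 e:=*(F_A\wedge\psi_p)-\chi^-j\kappa_B-\iota(\lambda\fF\fI)=O(\lambda^2w^{-2}).\label{eq:e}
\end{gather}
\end{prop}

\begin{proof}
The first two bounds follow from Proposition~\ref{prop:I} by scaling. For $r\leq2\lambda$ we have $\lambda^2w^{-2}\geq\frac15$, and $F_\bA-F_\bI$, $F_\bI^{2,0}$ and $\chi^-F_\bB$ are $O(1)$. For $2\lambda\leq r\leq r_0$,
\[ F_\bA=F_\bB+(F_\bI-F_{\bB_\infty})+[\mathbf b\wedge\mathbf i], \]
and both $F_\bI^{2,0}-F_{\bB_\infty}$ and $[\mathbf b\wedge\mathbf i]$ are $O(\lambda^2w^{-2})$. For $r\geq r_0$ we have $F_\bA=F_\bB+O(\lambda^2)$. This proves \eqref{eq:F}. Now \eqref{eq:e} follows from \eqref{eq:j} and Propositions~\ref{prop:wedge} and~\ref{prop:I}.
\end{proof}

\section{Weighted H\"older norms}

Fix $\delta=1/100$. For $y\in Y$, take the $C^{k,\delta}$ norm of $f$ on the ball about $y$ whose radius is a small fixed multiple of $w(y)$, measuring distances in units of $w(y)$. Multiply by $w(y)^\ell$ and take the supremum over $y$. This defines $\|f\|_{k;\ell}$. We abbreviate
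\[ \|f\|_0=\|f\|_{0;2+\delta},\qquad\|f\|_1=\|f\|_{1;1+\delta}. \]

\begin{prop}\label{prop:pi}
For $\ell\geq1$,
\begin{align*}
 \|\pi f\|_{C^{0,\delta}}&\lesssim\lambda^{2-\ell-\delta}\|f\|_{0;\ell},&
 \|\pi f\|_{C^{1,\delta}}&\lesssim\lambda^{-2\delta}\|f\|_1,\\
 \|\iota s\|_0&\lesssim\|s\|_{C^{0,\delta}},&
 \|\iota s\|_1&\lesssim\lambda^{-1}\|s\|_{C^{1,\delta}}.
\end{align*}
The same bounds hold if the kernel of $\iota$ and $\pi$ is replaced by any other kernel which is $O(\lambda w^{-3})$.
\end{prop}

\begin{proof}
The second line is immediate. Two values of $f$ at horizontal distance $d$ differ by at most a constant times $w^{-\ell-\delta}d^\delta\|f\|_{0;\ell}$. Moreover,
\[ \int_0^{2r_0}\lambda w^{-3-\ell-\delta}r^3\,\rd r\lesssim\lambda^{2-\ell-\delta}. \]
This gives the first bound. The second follows by differentiating under the integral.
\end{proof}

\section{Linear estimates}

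Let $L=L_A$, defined using $\psi_p$. For $u\in H_P$ put $Tu=*(F_A\wedge\rd\beta(u))$.

\subsection{Comparison with $D$}

\begin{prop}\label{prop:cross}
We have
\begin{enumerate}
\item[(a)] $\|L\iota s\|_0\lesssim\|s\|_{C^{1,\delta}}$ and $\|\pi L\iota s-Ds\|_{C^{0,\delta}}\lesssim\lambda^{1-\delta}\|s\|_{C^{1,\delta}}$;
\item[(b)] $\|\pi Lb\|_{C^{0,\delta}}\lesssim\lambda^{1-2\delta}\|b\|_1$ if $\pi b=0$;
\item[(c)] $\|Tu\|_0\lesssim|u|$ and $\|\pi Tu+u\|_{C^{0,\delta}}=o(1)|u|$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) On each fibre, $s$ is coclosed and has anti-self-dual differential. Hence $\rd_A\iota s$ is the sum of an anti-self-dual $(0,2)$--form which is $O(\lambda w^{-4})s$, the term $\sum e^i\wedge\nabla_{e_i}\iota s$, and a remainder $O(\lambda w^{-2})s$. By Proposition~\ref{prop:wedge} and $*=*_0+O(w)$,
\begin{equation}\label{eq:Liota}
 L\iota s=\Big(O(\lambda w^{-3})(s,\nabla s),\ \sum\gamma(e_i)\nabla_{e_i}\iota s+O(\lambda w^{-2})(s,\nabla s)\Big).
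\end{equation}
This gives the first bound. The connection on $\fI^*V\fM$ is given by $L^2$ projection, so the second bound follows from Proposition~\ref{prop:pi} with $\ell=2$.

(b) Write $b=(\xi,\sum a_ie^i+a^{0,1})$, and let $\rd_I^N$ be the fibrewise covariant derivative of $\bI$. The vertical component of $Lb$ is
\[ \sum\gamma(e_i)\nabla_{e_i}a^{0,1}+\rd^N_I\xi-\sum\gamma(e_i)\rd^N_Ia_i+O(w)\nabla b+O(1)b. \]
The last two terms are handled by Proposition~\ref{prop:pi} with $\ell=1+\delta$. Pair the other terms with $\iota s$, where $s$ runs through a smooth local frame of $\fI^*V\fM$. Since $s$ and $\gamma(e_i)s$ are fibrewise coclosed, integrating the second and third terms by parts leaves only terms containing $\rd\chi^+$. In the first term we may move $\nabla_{e_i}$ onto $\iota\gamma(e_i)s$, because $\pi b=0$. In each case we are left with the integral of $b$ against a kernel which is $O(\lambda w^{-3})$. Proposition~\ref{prop:pi} applies again.

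(c) Along $P_p$ we have $*(F_\bI^{0,2}\wedge\rd\beta(u))=i_uF_\bI^{0,2}$ up to a relative error $o(1)$, if the coefficients of $*$ and $\rd\beta(u)$ are frozen on $P_p$. By \eqref{eq:F},
\begin{equation}\label{eq:T}
 Tu=-\iota u+\chi^-{*}(F_{B_p}\wedge\rd\beta(u))+o(1)\,O(\lambda^2w^{-4})u+O(\lambda^2w^{-3})u.
\end{equation}
Both bounds follow from Proposition~\ref{prop:pi}.
\end{proof}

\subsection{Estimate on the kernel of $\pi$}

Let $\Pi b$ be the $L^2$ projection of $\chi^-b$ to $\ker L_B$, for the metric of $\psi_0$.

\begin{prop}\label{prop:perp}
If $\pi b=0$ and $h\in\ker L_B$, then $\|b\|_1+|h|\lesssim\|Lb-\chi^-jh\|_0+|\Pi b|$.
\end{prop}

\begin{proof}
At scale $w$ the metric and $F_A$ are bounded with all derivatives. By Schauder estimates it suffices to bound $\sup w^{1+\delta}|b|+|h|$. Suppose that this fails for every choice of $U'$ and $\lambda_0$. Then there are $z_i\to(0,\fI,0)$, with $\fI\in K$, and pairs $(b_i,h_i)$ for which this quantity equals one while the right-hand side tends to zero. We pass to subsequences freely.

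Away from $P$ we obtain a limit with $L_Bb=h$ and $|b|\lesssim r^{-1-\delta}$. Since $1+\delta<3$, the equation holds across $P$ in the sense of distributions. Self-adjointness gives $h=0$, and so $b\in\ker L_B$. Dominated convergence and $\Pi b_i\to0$ give $b=0$. Hence there are points $y_i$ with $w(y_i)\to0$ and $w^{1+\delta}|b_i|(y_i)\geq\frac12$. We magnify about the nearest point of $P_{p_i}$.

If $w(y_i)/\lambda_i\to\infty$, magnify by $1/w(y_i)$. We obtain a non-zero solution of the flat equation $Lb=0$ on $\R^3\times(\R^4\setminus0)$ with $|b|\leq r^{-1-\delta}$. As before, it is a solution on $\R^7$. Its components are harmonic, and they are bounded by the mean value property. So they are constant, and hence zero. This is a contradiction.

If $w(y_i)/\lambda_i$ is bounded, magnify by $1/\lambda_i$. We obtain a non-zero solution of $L_Ib=0$ on $\R^3\times\R^4$ with $|b|\lesssim(1+r)^{-1-\delta}$, where $I$ is the pullback of a finite energy ASD instanton. Bounded solutions of this equation are constant along $\R^3$; see \cite[Appendix A]{WK} and \cite[Section 8.1]{W}. On such solutions $L_I$ reduces to $\delta_I\oplus\delta_I^*$, so $b\in T_IM$. But $(1+r)^{-4-\delta}$ is integrable on $\R^4$, so the condition $\pi b_i=0$ passes to the limit and gives $b\perp T_IM$. This is again a contradiction.
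\end{proof}

\subsection{The extended operator}

Consider tuples $x=(s,b,h,u,\eta)$, where $s$ and $b$ are of class $C^{1,\delta}$, $\pi b=0$, $h\in\ker L_B$, $u\in H_P$ and $\eta\in H_\fI$. Put
\begin{align*}
 \bL x&=L(\iota s+b)+Tu-\chi^-jh-\iota\eta,\\
 \|x\|_\fX&=\|b\|_1+|h|+\lambda^{-1/4}\big(\|s\|_{C^{1,\delta}}+|u|+|\eta|\big),\\
 \|f\|_\fY&=\|f\|_0+\lambda^{-1/4}\|\pi f\|_{C^{0,\delta}}.
\end{align*}
By Proposition~\ref{prop:pi},
\begin{equation}\label{eq:crude}
 \|f\|_\fY\lesssim\lambda^{-1/4-2\delta}\|f\|_0.
\end{equation}
Let $\Pi's$ be the $L^2$ projection of $s$ to $H_\fI\oplus H_P$. Let $\fX$ be the space of tuples with $\Pi b=0$ and $\Pi's=0$, and let $\fY$ be the space of $0$-- and $1$--forms of class $C^{0,\delta}$.

\begin{prop}\label{prop:inv}
Every tuple as above satisfies
\[ \|x\|_\fX\lesssim\|\bL x\|_\fY+|\Pi b|+\lambda^{-1/4}|\Pi's|. \]
The operator $\bL\colon\fX\to\fY$ is invertible, with uniformly bounded inverse.
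\end{prop}

\begin{proof}
Put $m_1=\|b\|_1+|h|$ and $m_2=\|s\|_{C^{1,\delta}}+|u|+|\eta|$. Propositions~\ref{prop:cross} and~\ref{prop:perp} give
\[ m_1\lesssim\|\bL x\|_0+|\Pi b|+m_2. \]
Along $K$, the space $H_\fI\oplus H_P$ is both the kernel and the cokernel of $D$. So $m_2\lesssim\|Ds-u-\eta\|_{C^{0,\delta}}+|\Pi's|$ along $K$, and hence near $K$. Now use Proposition~\ref{prop:cross} and $\|\pi\chi^-jh\|_{C^{0,\delta}}\lesssim\lambda^{1-\delta}|h|$. After absorbing a term $o(1)m_2$, we get
\[ m_2\lesssim\|\pi\bL x\|_{C^{0,\delta}}+|\Pi's|+\lambda^{1-2\delta}m_1. \]
Multiply this by $\lambda^{-1/4}$, add it to the first inequality, and absorb. This proves the estimate.

The map $(s,b)\mapsto\iota s+b$ is an isomorphism onto the forms of class $C^{1,\delta}$, and $L$ has index zero. The number of constraints defining $\fX$ equals the number of variables $(h,u,\eta)$. So $\bL$ has non-negative index on $\fX$. Being injective, it is invertible.
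\end{proof}

\section{Quadratic estimate}

For $x\in\fX$ write $\iota s+b=(\xi,a)$, $h=(h^0,h^1)$ and $\tilde A=A+a$. We solve
\begin{equation}\label{eq:main}
\begin{split}
 \rd_A^*a&=\chi^-h^0,\\
 *\big(F_{\tilde A}\wedge(\psi_p+\rd\beta(u))\big)+\rd_A\xi&=\chi^-j(\kappa_B+h^1)+\iota(\lambda\fF\fI+\eta).
\end{split}
\end{equation}
This is the equation $e+\bL x+\bQ(x)=0$, where
\[ \bQ(x)=\tfrac12*([a\wedge a]\wedge\psi_p)+*\big((\rd_Aa+\tfrac12[a\wedge a])\wedge\rd\beta(u)\big). \]

\begin{prop}\label{prop:Q}
For tuples with $\|x\|_\fX,\|x'\|_\fX\leq\lambda$,
\[ \|\bQ(x)-\bQ(x')\|_\fY\lesssim\lambda^{-3/2}(\|x\|_\fX+\|x'\|_\fX)\|x-x'\|_\fX. \]
\end{prop}

\begin{proof}
We bound the multilinear terms on tuples of norm one. For these, $s$ and $u$ have size at most $\lambda^{1/4}$.

The form $[\iota s\wedge\iota s']$ has type $(0,2)$ and is $O(\lambda^2w^{-6})ss'$. Its contribution to $\|\cdot\|_0$ is therefore $\lesssim\lambda^{-2+1/2}$. The form $*_0([\iota s\wedge\iota s']\wedge(\vol_N+\sigma))$ is horizontal. So the vertical part of the contribution is $O(\lambda^2w^{-5})ss'$, and its image under $\lambda^{-1/4}\pi$ is $\lesssim\lambda^{-3/4-\delta}$.

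The other bilinear terms come from $[\iota s\wedge b']$, $[b\wedge b']$ and $\rd_Aa\wedge\rd\beta(u')$. Each is $\lesssim\lambda^{-3/4}$ in $\|\cdot\|_0$, and \eqref{eq:crude} suffices. By the same bounds, the trilinear term is $\lesssim\lambda^{-3/2-2\delta}$ in $\|\cdot\|_\fY$. It carries an extra factor $\|x\|_\fX\leq\lambda$.
\end{proof}

Put $R=\lambda^{7/4-2\delta}$. By \eqref{eq:e} and \eqref{eq:crude}, $\|e\|_\fY\lesssim R$. Since $\lambda^{-3/2}R\to0$, the contraction principle gives a solution $x=x(z)\in\fX$ of \eqref{eq:main} with
\begin{equation}\label{eq:size}
 \|x\|_\fX\lesssim R,\qquad\text{and hence}\qquad\|a\|_{1;1}\lesssim\lambda^{1-2\delta}.
\end{equation}
It is unique in a ball of radius $c\lambda^{3/2}$. By the implicit function theorem and elliptic regularity, $(\xi,a)$ is smooth on $U\times Y$. Define $\tilde A_z=\tilde A$ and
\[ \tk=(\tk_B,\tk_P,\tk_\fI)=\kappa+(h^1,u,\eta). \]

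\begin{prop}\label{prop:der}
Let a dot denote the covariant derivative along the lift of a vector $\dot z$ with $|\dot z|_{\rm cyl}=1$. Then
\[ |\dot h|+|\dot u|+|\dot\eta|+\|\dot a\|_{L^2}\lesssim\lambda^{4/3}. \]
\end{prop}

\begin{proof}
Differentiating the equation gives
\[ \bL\dot x+\rd\bQ_x\dot x=-\dot e-\dot\bL x-\dot\bQ(x). \]
The pointwise estimates used above, in particular \eqref{eq:e}, \eqref{eq:Liota} and $F_A=O(\lambda^2w^{-4})+O(1)$, can be differentiated in $z$. So the right-hand side is $\lesssim\lambda^2+R+\lambda^{-3/2}R^2\lesssim R$ in $\|\cdot\|_0$.

The tuple $\dot x$ need not satisfy $\pi\dot b=0$. Put $c=(\pi\iota)^{-1}\pi\dot b=-(\pi\iota)^{-1}\dot\pi b$. By Proposition~\ref{prop:pi}, $\|c\|_{C^{1,\delta}}\lesssim\lambda^{-2\delta}R$. Replace $(\dot s,\dot b)$ by $(s',b')=(\dot s+c,\dot b-\iota c)$. This does not change the left-hand side, and now $\pi b'=0$. Differentiating the other constraints gives $|\Pi b'|+|\Pi's'|\lesssim\lambda^{-2\delta}R$.

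By \eqref{eq:crude} and Propositions~\ref{prop:inv} and~\ref{prop:Q}, the modified tuple has norm
\[ \lesssim\lambda^{-1/4-2\delta}R=\lambda^{3/2-4\delta}\leq\lambda^{4/3}. \]
Finally, $(\dot\xi,\dot a)=\dot\iota s+\iota s'+b'$. The maps $\iota$ and $\dot\iota$ are bounded from $C^0$ to $L^2$, and $\|b'\|_{L^2}\lesssim\|b'\|_1$.
\end{proof}

Together with \eqref{eq:size}, this proves Theorem~\ref{thm:red}(ii).

\section{The reduced Chern--Simons functional}\label{sec:CS}

In this section $\|\cdot\|$ is the $L^2$ norm on $Y$. Define $J(h,u,\eta)=\chi^-h+\iota(u+\eta)$ for $(h,u,\eta)\in H$. Since $\pi\iota=1+O(\lambda^2)$ and $\|\iota s\|_{L^1}\lesssim\lambda\|s\|_{C^0}$, the map $J$ is an isometry up to a factor $1+o(1)$.

\begin{prop}\label{prop:grad}
$\|{*}(F_{\tilde A}\wedge\psi_t)-J\tk\|\leq(\frac1{10}+o(1))|\tk|$.
\end{prop}

\begin{proof}
Put $o_z=\chi^-j\tk_B+\iota\tk_\fI$. Since $\psi_p+\rd\beta(u)=\psi_t+\rd\beta(\tk_P)$, equation \eqref{eq:main} gives
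\[ *(F_{\tilde A}\wedge\psi_t)=o_z-*(F_{\tilde A}\wedge\rd\beta(\tk_P))-\rd_A\xi. \]
By \eqref{eq:size}, $\|F_{\tilde A}-F_A\|=o(1)$. So, by \eqref{eq:T} and \eqref{eq:thin}, the middle term with its sign differs from $\iota\tk_P$ by at most $(\frac1{10}+o(1))|\tk_P|$. It remains to show that $\|\rd_A\xi\|=o(1)|\tk|$.

We claim that $\|\xi/w\|\lesssim\|\rd_A\xi\|$ whenever $\Pi\xi=0$. The inequalities of Hardy and Kato give $\|\xi/w\|\lesssim\|\rd_A\xi\|+\|\xi\|$. If the claim failed, there would be $z_i$ as in Proposition~\ref{prop:perp} and sections $\xi_i$ with $\Pi\xi_i=0$, $\|\xi_i\|=1$ and $\|\rd_A\xi_i\|\to0$. Since $\|\xi_i/w\|$ is bounded, no mass concentrates along $P$. So a subsequence converges to a non-zero $B$--parallel section on $Y\setminus P$. It extends across $P$ and is orthogonal to $H^0$, which is absurd.

Now pair the second equation of \eqref{eq:main} with $\rd_{\tilde A}\xi$. By the Bianchi identity,
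\[ \langle\rd_A\xi,\rd_{\tilde A}\xi\rangle=\langle\rd_{\tilde A}^*o_z,\xi\rangle. \]
Since $w|a|=o(1)$, the claim yields $\|\rd_A\xi\|\lesssim\|w\,\rd_A^*o_z\|+o(1)|\tk|$. By \eqref{eq:Liota}, $\rd_A^*\iota\tk_\fI=O(\lambda w^{-3})\tk_\fI$. Also
\[ \rd_A^*(\chi^-j\tk_B)=\chi^-\rd_{B_p}^*j\tk_B+O(\lambda^2w^{-3})\tk_B, \]
and $\rd_{B_p}^*j$ vanishes at $p=0$. Since $\|\lambda w^{-2}\|\lesssim\lambda|\log\lambda|^{1/2}$, we get $\|w\,\rd_A^*o_z\|=o(1)|\tk|$.
\end{proof}

Thus $\tilde A_z$ is a $G_2$--instanton for $\psi_t$ if $\tk(z)=0$. The assertion about bubbling follows from the construction of $A_z$, from \eqref{eq:size} and from elliptic regularity. This proves Theorem~\ref{thm:red}(i).

Let $\tilde\bA=\bA+a$, a connection over $U\times Y$. For $\dot z\in TU_t$, let $V(\dot z)$ be the restriction of $i_{(\dot z,0)}F_{\tilde\bA}$ to $Y$. Up to gauge, this is the variation of $\tilde A_z$.

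\begin{prop}\label{prop:var}
With the identification \eqref{eq:TU}, $\|V(\dot z)-J\dot z\|=o(1)|\dot z|$.
\end{prop}

\begin{proof}
Write $(\dot z,0)$ as the lift $(\dot z,X)$ minus $X$. The contribution of $a$ to $V$ is $\dot a$, plus terms bounded by $(|\nabla a|+|a|)|\dot n|$. By Proposition~\ref{prop:der}, $\|\dot a\|\lesssim\lambda^{1/3}|\dot z|$. By \eqref{eq:size}, the other terms are $o(1)|\dot z|$ in $L^2$.

For the contribution of $\bA$ we use \eqref{eq:F}. The remainder there contributes at most a constant times $\|\lambda^2w^{-2}\|\,|\dot z|_{\rm cyl}=o(1)|\dot z|$. Since $\|\lambda^2w^{-3}\|\lesssim\lambda$, the other terms contribute
\[ \chi^-\partial_{\dot z}B_p+\iota\big(X^\perp+\lambda\nabla_{\dot z}\fI+\dot\lambda\hat v\big)+o(1)|\dot z|, \]
where $X^\perp$ is the normal part of $X$ along $P_p$.

At $p=0$ we have $X^\perp=\dot n$ and $\partial_n\kappa_P=0$, and hence $\partial_{\dot z}B_p=\dot\theta$. Along $K$, the tangent space of the fibre of $U'$ over $p=0$ lies in $H_\fI$. So $\lambda(1-\pr)\nabla_{\dot z}\fI=o(1)|\dot z|$. The proposition follows.
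\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}(iii)]
The $1$--form
\[ \dot z\mapsto\int_Y\langle V(\dot z)\wedge F_{\tilde A}\rangle\wedge\psi_t \]
on $U_t$ is the fibre integral of $\frac12\langle F_{\tilde\bA}\wedge F_{\tilde\bA}\rangle\wedge\psi_t$. The glued bundle agrees with $E_0$ off $\bP$. So its characteristic class differs from that of $E_0$ by a multiple of the Thom class of $\bP$, and the multiple is fixed by $M$. Both classes are pulled back from the product of $Y$ with a ball of parameters $(n,\theta)$. Hence the $1$--form is exact. Let $f_t$ be a primitive. Propositions~\ref{prop:grad} and~\ref{prop:var} give
\[ |\rd f_t(\dot z)-\langle\tk,\dot z\rangle|\leq(\tfrac1{10}+o(1))|\tk||\dot z|.\qedhere \]
\end{proof}

\section{Conclusion of the proofs of Theorems~\ref{thm:A}--\ref{thm:C}}

We use the Conley index for local flows on locally compact metric spaces \cite{Conley,Sal}. An isolating neighbourhood remains isolating for nearby flows. The index is constant along a family of flows with a common isolating neighbourhood. The index of a product is the smash product of the indices.

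\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $W$ be a small compact neighbourhood of $K$ in $U'_0$, and identify $U'_t$ with $U'_0$ near $W$. If the theorem fails, then by Theorem~\ref{thm:red}(i) we can choose $W$ and $\lambda_1>0$ such that $\tk$ has no zero in $W\times(0,\lambda_1]$ for any small $t$. We derive a contradiction.

\emph{Step 1. At $t=0$ the set $W$ isolates $K$ for $Z$, and the index $\mathfrak h$ is not trivial.}
Consider a complete orbit in $W$. Its component $n$ is a bounded orbit of a gradient-like flow with a single rest point, so $n=0$. Then $\theta=0$ for the same reason. Finally, $\mathcal S$ vanishes on $K$, so the orbit lies in $K$.

Trivialise $U_0'$ over the parameters $(n,\theta)$ near $K$. Deform $Z$ to a product by multiplying, in each equation, the preceding variables by a factor in $[0,1]$. The same argument applies throughout this deformation. So $\mathfrak h$ is the smash product of the three indices of Definition~\ref{def:essential}. By the K\"unneth formula it has non-zero reduced homology.

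\emph{Step 2. Extension to $\lambda=0$.}
In the cylindrical metric, the vector fields $\tk$ and $\kappa$ differ in $C^1$ by at most a constant times $\lambda^{1/3}$. So, in the coordinate $\lambda^{1/3}$, the field $-\tk$ extends to a Lipschitz vector field on $U'_t\times[0,\lambda_0)$. It is tangent to the boundary and equals $Z$ there.

The gradient of $f_t$ is bounded in the conical metric. So $f_t$ extends continuously to $W\times[0,\lambda_1]$. Along orbits with $\lambda>0$ it decreases at a rate of at least $\frac34|\tk|^2$. Since $\tk$ has no zeros, every complete orbit in $W\times(0,\lambda_1]$ has $\lambda\to0$ at both ends.

For $t=0$, both limit sets of such an orbit lie in $K\times\{0\}$, by Step~1. But $f_0$ is constant there, because the diameter of $K\times\{\lambda\}$ tends to zero. So there is no such orbit. Hence $W\times[0,\lambda_1]$ is an isolating neighbourhood for all small $t$. Its index $\mathfrak h'$ is independent of $t$.

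\emph{Step 3. Computation of $\mathfrak h'$ for $t\neq0$.}
Fix a small $t\neq0$. Let $\varsigma=\pm1$ be the sign which the hypothesis prescribes for $\nu$ at $t$. Consider the line segment of vector fields joining $-\tk$ to the product field $(Z,\ \dot\lambda=-\varsigma\lambda)$.

We claim that there are $T_0,\lambda_2>0$ such that $\varsigma\log\lambda$ drops by at least one along every orbit segment of duration $T_0$ in $W\times(0,\lambda_2]$, for each of these fields. Otherwise, take time averages along longer and longer segments with $\lambda\to0$. In the limit we obtain a $Z$--invariant probability measure on $W$ for which some convex combination of $\varsigma\hat\nu$ and $1$ has non-positive integral. By Poincar\'e recurrence the measure is supported on zeros of $Z$. There $\varsigma\hat\nu>0$, which proves the claim.

The claim excludes orbits with $\lambda\to0$ at both ends. So, by Step~2, the maximal invariant set of $-\tk$ in $W\times[0,\lambda_1]$ lies in the boundary. The claim also shows that $W\times[0,\lambda_2]$ isolates this same set for every field on the segment. Hence $\mathfrak h'$ is the smash product of $\mathfrak h$ with the index of $0$ for $\dot\lambda=-\varsigma\lambda$ on $[0,\infty)$.

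For $\varsigma=1$ the latter index is $S^0$, so $\mathfrak h'=\mathfrak h$. For $\varsigma=-1$ it is the contractible space $[0,1]/\{1\}$, so $\mathfrak h'$ is trivial. Both signs occur, which contradicts Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $K=\{\fI\}$. Since the stabiliser of $B$ is finite, the slice theorem shows that $(0,\fI)$ is an isolated zero of $(\kappa_B,\kappa_P,\fF\fI)$ on $U'$. By Theorem~\ref{thm:red}(ii), the maps $(\tk_B,\tk_P,\lambda^{-1}\tk_\fI)$ converge to this map in $C^1$ as $\lambda\to0$. The degree is not zero. So they have zeros for every small $\lambda$, and these converge to $(0,\fI)$. If the zero is regular, the nearby zero is unique and depends continuously on $\lambda$. Now apply Theorem~\ref{thm:red}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $K$ to be the projective space of $\ker D_0\cong\R^d$. Identify the small eigenspaces of $D_t$ isometrically with $\R^d$. Then $U_t$ is a punctured ball in $\R^d$ modulo $\pm1$, with $\lambda=|\Phi|$ and $\kappa(\Phi)=D_t\Phi$. By Theorem~\ref{thm:red}(ii), $\tk$ lifts to a $C^1$ vector field on the whole ball, with derivative $D_t$ at $0$. The function $f_t$ extends continuously to $0$.

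Suppose that, for all small $t$, the field $\tk$ has no other zero in some fixed ball about $0$. Since $f_t$ is a strict Lyapunov function, this ball isolates $\{0\}$ for all small $t$. For $t\neq0$ the index is a sphere, whose dimension is the number of negative eigenvalues of $D_t$ on $\R^d$. So the spectral flow vanishes, contrary to our hypothesis. Therefore there are zeros $(t_i,\Phi_i)\to(0,0)$ with $\Phi_i\neq0$. Pass to a subsequence for which $\Phi_i/|\Phi_i|$ converges, and apply Theorem~\ref{thm:red}(i).
\end{proof}

\section{A wall-crossing with holonomy $G_2$}

We prove Theorem~\ref{thm:D} using a generalised Kummer construction. The torus $P$ will be almost flat. The sign of its small Dirac eigenvalue will depend on which of two families of Eguchi--Hanson spaces is larger.

\subsection{The orbifold}

Give $\R^7$ the form
\[ \phi_{\rm flat}=\rd x^{123}+\rd x^{145}+\rd x^{167}+\rd x^{246}-\rd x^{257}-\rd x^{347}-\rd x^{356}. \]
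Let $\Gamma$ be the group generated by the lattice
\[ \mathcal L=\{l\in\tfrac12\Z^7: l_1,l_3,l_5\in\Z,\ \ l_6\equiv l_7\equiv l_2+l_4\bmod\Z\} \]
and by the first three of the following involutions, all of which preserve $\phi_{\rm flat}$:
\begin{align*}
 g_1(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
 g_2(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
 g_3(x)&=(-x_1,x_2,\tfrac12-x_3,x_4,\tfrac12-x_5,x_6,-x_7),\\
 \varrho(x)&=(\tfrac12-x_1,x_4,-x_5,x_2,-x_3,\tfrac14-x_6,x_7).
\end{align*}
Then $\Gamma/\mathcal L=\Z_2^3$. The involution $\varrho$ normalises $\mathcal L$, exchanges $g_1$ and $g_2$, and fixes $g_3$ modulo $\mathcal L$.

Elements of the coset $g_1g_2\mathcal L$ translate $(x_6,x_7)$ non-trivially. Those of $g_1g_3\mathcal L$ translate $x_5$, and those of $g_2g_3\mathcal L$ and $g_1g_2g_3\mathcal L$ translate $x_3$. Hence the non-trivial elements with fixed points lie in the cosets $g_i\mathcal L$, and their fixed $3$--planes are pairwise disjoint. We say that these planes have \emph{type} $i$.

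The planes of type $1$ fall into two $\Gamma$--invariant classes, given by
\[ (x_4,x_5,x_6,x_7)\in\tfrac12\Z^4\qquad\text{and}\qquad(x_4,x_5,x_6,x_7)\in\tfrac12\Z^4+\tfrac14(1,0,1,1). \]
Assign weights $c_S=c_1$ and $c_S=c_2$ to the planes $S$ in these two classes, and to their images under $\varrho$. Assign the weight $c_3$ to the planes of type $3$. Let $e_S=\partial_1$ for types $1$ and $2$, and $e_S=\partial_6$ for type $3$. The vector $e_S$ is tangent to $S$ and defines a complex structure on $S^\perp$. The data $(c_S,\pm e_S)$ are invariant under $\Gamma$ and $\varrho$.

The fixed plane of $\varrho$ is
\[ \tilde P=\{x_1=\tfrac14,\ x_6=\tfrac18,\ x_2=x_4,\ x_3=-x_5\}. \]
If $g\in\Gamma$ and $g\tilde P$ meets $\tilde P$, then $g$ is a translation. Indeed, the coordinate $x_1$ excludes all cosets involving $g_3$, and $x_6$ excludes $g_1\mathcal L$ and $g_2\mathcal L$. For $g_1g_2$ followed by a translation $l$ we would need $l_6=\frac12$ and $l_2=l_4$, which is impossible in $\mathcal L$. So $\tilde P$ descends to an embedded flat torus $P$ in the smooth part of $\R^7/\Gamma$.

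\subsection{The torsion-free structures}

Let $c_1,c_2,c_3>0$. Let $Y$ be the resolution of $\R^7/\Gamma$ obtained by blowing up each $S^\perp/{\pm1}$. Its fundamental group is the quotient of $\Gamma$ by the subgroup generated by elements with fixed points \cite{Arm}. This group is finite, because the $(-1)$--eigenspaces of $g_1,g_2,g_3$ span $\R^7$. So every torsion-free $G_2$--structure on $Y$ has holonomy $G_2$ \cite[Proposition 10.2.2]{Joyce}.

Near $S$, the form $\phi_{\rm flat}$ contains the summand $e_S^\flat\wedge\frac i2\partial\bar\partial r^2$, where $r$ is now the distance from $S$. Replace $r^2$ by the Eguchi--Hanson potential
\[ r^2-\varepsilon^4c_Sr^{-2}+O(\varepsilon^8r^{-6}), \]
interpolated to $r^2$ over a fixed small annulus. This gives a closed $\varrho$--invariant $G_2$--structure $\phi^\varepsilon$ on $Y$, which depends analytically on $(c_1,c_2,c_3)$. We have $\rd^*\phi^\varepsilon=\rd^*\tau$ for a $\varrho$--invariant $3$--form $\tau$, also analytic in the weights, which is supported in the annuli and is $O(\varepsilon^4)$ with all derivatives. The injectivity radius is $\gtrsim\varepsilon$ and the curvature is $\lesssim\varepsilon^{-2}$.

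Under these bounds, Joyce's existence theorem \cite[Theorem 11.6.1]{Joyce}, in the form established in its proof by means of \cite[Theorem 10.3.7]{Joyce}, states the following. For small $\varepsilon$ there is a smooth exact $3$--form $\zeta$ with $\|\zeta\|_{C^0}\lesssim\varepsilon^{1/2}$, such that $\phi^\varepsilon+\zeta$ is torsion-free and
\begin{equation}\label{eq:Joyce}
 \rd^*\zeta=\rd^*(\tau+\mathcal N(\zeta)).
\end{equation}
Here $\mathcal N(\zeta)$ is a fixed linear combination of $\langle\zeta,\phi^\varepsilon\rangle\tau$ and of the Hodge dual of the non-linear part, at $\phi^\varepsilon$, of the map $\Theta\colon\phi\mapsto*_\phi\phi$. The constants are uniform for weights in a compact subset of $(0,\infty)^3$.

The map $\mathcal N$ is pointwise and analytic, $\mathcal N(0)=0$, and its derivative is $\lesssim|\tau|+|\zeta|$. Pairing \eqref{eq:Joyce} with exact forms has three consequences.
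\begin{itemize}
\item A $C^0$--small exact solution is unique. So $\zeta$ is $\varrho$--invariant.
\item The linearisation of \eqref{eq:Joyce} is invertible on exact forms in $L^2$, and hence in H\"older spaces by elliptic regularity. So $\zeta$ depends analytically on the weights.
\item $\|\zeta\|_{L^2}\lesssim\varepsilon^4$. Near $P$ we have $\phi^\varepsilon=\phi_{\rm flat}$ and $\tau=0$, so interior estimates give $\zeta=O(\varepsilon^4)$ there, with all derivatives.
\end{itemize}
As a component of the fixed set of $\varrho$, the torus $P$ is associative for $\phi^\varepsilon+\zeta$ \cite[Proposition 10.8.1]{Joyce}.

\subsection{The small eigenvalue}

Give $P$ the spin structure which has parallel spinors in the flat metric. For a small perturbation $h$ of this metric, the Dirac operator has a single small eigenvalue. It has real multiplicity four, and its eigenspinors are close to constants, hence nowhere vanishing. By Downes, Levitin and Vassiliev \cite[Theorem 2.1]{DLV}, this eigenvalue is $q(h)$ up to terms of third order in $h$, where
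\begin{equation}\label{eq:q}
 q(h)=\pm\frac i{16}\sum_{k\neq0}\sum_{e}\det\big(k,\ \hat h(k)e,\ \overline{\hat h(k)e}\big).
\end{equation}
Here $\hat h(k)$ are the Fourier coefficients, $e$ runs through an orthonormal basis of $k^\perp$, and the sign is a convention. They state the formula for a cubic torus, and $P$ is finitely covered by one. Adding a constant tensor or a Lie derivative of the flat metric to $h$ does not change $q(h)$.

For $i=1,2,3$, let $G_i$ be a periodic function on the $\R^4$ perpendicular to the planes of type $i$, with the following properties. It has constant Laplacian away from these planes, and $G_i-c_Sr^{-2}$ is smooth near each of them. With $I$ the complex structure on this $\R^4$, put
\[ h_i=\nabla^2G_i+\nabla^2G_i(I\cdot,I\cdot). \]
Since $\varrho$ fixes $P$ pointwise, $h_1|_P=h_2|_P$. So
\[ q(c_1,c_2,c_3):=q\big((2h_1+h_3)|_P\big) \]
is the value of $q$ on $(h_1+h_2+h_3)|_P$. It is a quadratic form in the weights.

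\begin{prop}\label{prop:nu}
The small eigenvalue of $P$ for $\phi^\varepsilon+\zeta$ is $\varepsilon^8\big(C\,q(c_1,c_2,c_3)+o(1)\big)$ as $\varepsilon\to0$, where $C>0$ is a universal constant.
\end{prop}

\begin{proof}
Any sequence $\varepsilon\to0$ has a subsequence along which $\varepsilon^{-4}(\phi^\varepsilon+\zeta-\phi_{\rm flat})$ converges to a form $\rho$. The convergence is weak in $L^2_{\rm loc}$ away from the planes, and smooth near $P$. The non-linear terms in $\Theta$ are $O(\varepsilon^8)$ in $L^1_{\rm loc}$. So, away from the planes,
\begin{equation}\label{eq:lin}
 \rd\rho=0,\qquad\rd(\Theta'\rho)=0,
\end{equation}
where $\Theta'$ is the derivative at $\phi_{\rm flat}$.

Let $\rho'$ be the sum over the three types of $-e_S^\flat\wedge\frac i2\partial\bar\partial G_i$. It also solves \eqref{eq:lin}, because $\frac i2\partial\bar\partial G_i$ is a constant form plus a closed anti-self-dual form. By the choice of $G_i$ and the bound on $\|\zeta\|_{L^2}$, the difference $\rho-\rho'$ lies in $L^2(\R^7/\mathcal L)$. The planes have codimension four, so $\rho-\rho'$ solves \eqref{eq:lin} on the whole torus.

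A Fourier coefficient of $\rho-\rho'$ at $k\neq0$ has the form $k\wedge\mu$ with $\mu\in\Lambda^2k^\perp$. Under $\SU(3)$, the space $\Lambda^2k^\perp$ splits into pieces of dimensions $1$, $6$ and $8$. The first two give the forms $k\wedge i_v\phi_{\rm flat}$. On the third, $\Theta'(k\wedge\mu)=-{*}(k\wedge\mu)$, so the second equation of \eqref{eq:lin} forces this component to vanish. Hence $\rho-\rho'$ is a constant plus a Lie derivative of $\phi_{\rm flat}$. The vector field is smooth near $P$, since the Killing operator has injective symbol.

Up to a constant tensor, the variation of the metric induced by $\rho'$ is a fixed non-zero multiple of $h_1+h_2+h_3$. Since $P$ is totally geodesic in the flat metric, Lie derivatives of this metric restrict to Lie derivatives on $P$. The claim follows from \eqref{eq:q}.
\end{proof}

\begin{prop}\label{prop:sign}
$q(1,0,0)=-q(0,1,0)\neq0$.
\end{prop}

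\begin{proof}
The functions $y=(x_4,x_5,x_7)$ are linear coordinates on $\tilde P$. For the weights $(1,0,0)$, the poles of $G_1$ form the lattice $\frac12\Z^4$. For $0<x_6<\frac12$, up to a quadratic polynomial in $x_6$,
\[ G_1=\sum_{k\in4\pi\Z^3\setminus0}(a_k+b_k)e^{ik\cdot y},\qquad a_k=C_ke^{-|k|x_6},\quad b_k=C_ke^{-|k|(1/2-x_6)}, \]
with $C_k>0$ and $|k|^2=k_4^2+k_5^2+k_7^2$.

An exponential $e^{\xi\cdot x}$ contributes $(\xi\otimes\xi+I\xi\otimes I\xi)e^{\xi\cdot x}$ to $h_1$. We may take $I\rd x_4=\rd x_5$ and $I\rd x_6=\rd x_7$. Modulo $k\otimes k$, the Fourier coefficient of $h_1|_P$ at $k$ is therefore
\[ a_k\,v\otimes v+b_k\,\bar v\otimes\bar v,\qquad v=(-ik_5,\ ik_4,\ -|k|), \]
in the basis $(\rd x_4,\rd x_5,\rd x_7)$. The inner sum in \eqref{eq:q} equals
\[ (a_k^2-b_k^2)\det(k,v,\bar v)\sum_e|v(e)|^2. \]
In the same basis,
\[ i\det(k,v,\bar v)=2|k|(k_4^2+k_5^2). \]
Passing to an orthonormal basis multiplies this by a fixed non-zero constant. On $P$ we have $x_6=\frac18$, so $a_k>b_k$. Thus no two terms of \eqref{eq:q} have opposite signs, and not all terms vanish.

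For the weights $(0,1,0)$ the poles are translated by $\frac14(1,0,1,1)$. This multiplies each Fourier coefficient by a phase and replaces $x_6=\frac18$ by $\frac38$. So it exchanges $a_k$ and $b_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Proposition~\ref{prop:sign} there is a $c>0$ such that $q(1,c,c)$ and $q(c,1,c)$ have opposite signs. Join these weights by a line segment, and fix $\varepsilon$ small. We obtain an analytic family $\phi_t$ of $\varrho$--invariant structures with holonomy $G_2$. The small eigenvalue $\nu(t)$ of $P$ is analytic. By Proposition~\ref{prop:nu} it has opposite signs at the two ends. So it has an isolated zero at which it changes sign. We call this point $t=0$ and restrict to a small interval around it. This proves the first assertion.

Let $B$ be the trivial $\SU(2)$--connection. Then $H^1=0$, because $b^1(Y)=0$. Let $K$ be the projective space of $\ker D_0\cong\mathbf H$. Apply Theorem~\ref{thm:red}, equivariantly with respect to $\varrho$ and the constant gauge transformations.

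The involution $\varrho$ acts by $-1$ on $N$, and hence on $H_P$. It acts trivially on the centred instantons of charge one. So, along the fixed locus $\{n=0\}$, we have $\kappa_P=0$, $P_p=P$ and $\kappa=\lambda\nu(t)\hat v$, and $\grad f_t$ has no component in $H_P$. The group $\SU(2)$ preserves $\rd f_t$, hence $f_t$, and it acts transitively on the unit sphere of the small eigenspace. Therefore, along $\{n=0\}$,
\[ \grad f_t=\lambda\,\tilde\nu(t,\lambda)\,\hat v \]
for a continuous real function $\tilde\nu$.

By Theorem~\ref{thm:red}(ii) and (iii), $|\tilde\nu-\nu|\leq\frac14|\nu|+O(\lambda^{1/3})$. So for every small $\lambda$ the intermediate value theorem gives a zero $t(\lambda)$ of $\tilde\nu(\cdot,\lambda)$, and $t(\lambda)\to0$. By (iii), $\tk$ vanishes there. Theorem~\ref{thm:red}(i) gives the instantons $A_\lambda$. They are irreducible for small $\lambda$, because the ASD instanton of charge one is irreducible.
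\end{proof}

\end{document}
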